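\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage[american]{babel}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\title[Addition theorems for matroid bases]{Addition Theorems for matroid bases:\\ a proof of the Schrijver--Seymour conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{defi}{Definition}
\newtheorem{theo}{Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{rem}{Remark}

\DeclareMathOperator{\stab}{stab}
\DeclareMathOperator{\cl}{cl}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}

\begin{document}

\maketitle

\begin{abstract}
In this article, we prove the conjecture made by Schrijver and Seymour in 1990, for all matroids and all abelian groups. Precisely, let the elements of a matroid $M$ be weighted by a map $w$ to an abelian group $G$, let $\Sigma(M)$ be the set of the weights of its bases and let $H$ be the stabilizer of $\Sigma(M)$. Then
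\[|\Sigma(M)|\geq|H|\Bigl(\sum_{Q\in G/H}r\bigl(w^{-1}(Q)\bigr)-r(M)+1\Bigr).\]
This is a common generalization of the theorems of Kneser, of Schrijver--Seymour and of DeVos--Goddyn--Mohar.

We obtain it from a stronger statement: when $\Sigma(M)$ is aperiodic, the difference between the sum of the ranks of the weight classes and the number of weights of bases cannot decrease in a quotient of $G$. The proof is an induction on the rank, in which this statement is proved together with two inequalities on one-element contractions. As a consequence, we bound the number of subsums of independent elements whose number of terms is bounded on both sides.
\end{abstract}

\section{Introduction}

In this article, $G$ is an abelian group. For a finite non-empty subset $A$ of $G$, we write $\stab(A)=\{g\in G\mid A+g=A\}$. The set $A$ is \emph{$H$-periodic} if $H\subset\stab(A)$, and \emph{aperiodic} if $\stab(A)$ is the trivial subgroup, which we denote by $0$. The image of $A$ in a quotient $G/H$ is denoted by $A/H$.

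The Cauchy--Davenport theorem \cite{Ca,Da} states that $|A+B|\geq\min\{p,|A|+|B|-1\}$ in $\mathbb{F}_p$. In an arbitrary abelian group, the minimum has to be replaced by a stabilizer.

\begin{theo}[Kneser \cite{Kn}]
Let $A$ and $B$ be finite non-empty subsets of $G$ and let $H=\stab(A+B)$. Then
\[|(A+B)/H|\geq|A/H|+|B/H|-1.\]
\end{theo}

Many later addition theorems restrict the terms that may be added together. Dias da Silva and Hamidoune \cite{DH} consider the sums of exactly $h$ distinct elements of a subset of $\mathbb{F}_p$. Balandraud \cite{EB} considers the sums of at least $\alpha$ distinct elements, and asks what happens when the number of terms is bounded on both sides. In each of these problems, the admissible sets of terms are the bases of a matroid, once some terms equal to zero have been added. We refer to \cite{Ox} for matroids; the rank function is denoted by $r$ and the closure by $\cl$.

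\begin{defi}
A \emph{weighted matroid} is a matroid $M$ on a finite set $E$, together with a map $w:E\to G$. For $X\subset G$ we write $E_X=w^{-1}(X)$, and $E_g=E_{\{g\}}$. The set of the weights of the bases of $M$ is
\[\Sigma(M)=\Bigl\{\sum_{x\in B}w(x)\Bigm| B\text{ is a base of }M\Bigr\}.\]
\end{defi}

Motivated by the weights of the spanning trees of a graph, Schrijver and Seymour extended the Cauchy--Davenport theorem to this setting.

\begin{theo}[Schrijver, Seymour \cite{SS}]\label{prime}
If $M$ is weighted in $\mathbb{F}_p$, then
\[|\Sigma(M)|\geq\min\Bigl\{p,\sum_{g\in\mathbb{F}_p}r(E_g)-r(M)+1\Bigr\}.\]
\end{theo}

They conjectured that Kneser's theorem extends in the same way.

\begin{conj}[Schrijver, Seymour \cite{SS}]
If $M$ is weighted in an abelian group $G$ and $H=\stab(\Sigma(M))$, then
\[|\Sigma(M)|\geq|H|\Bigl(\sum_{Q\in G/H}r(E_Q)-r(M)+1\Bigr).\]
\end{conj}

The main step so far is the theorem of DeVos, Goddyn and Mohar \cite{DGM}. It proves the conjecture for the matroids obtained from a uniform matroid by adding parallel elements, that is, for the sums of $\ell$ elements taken from distinct members of a sequence of sets. For general matroids, the conjecture holds when $G$ is cyclic of prime power order or when $|G|$ is a product of two primes (\cite{DGM}, see also \cite{LX}). Hamidoune and da Silva \cite{HS} treated the case where every non-zero difference of two weights generates $G$. The conjecture has reappeared in the study of matroid bases with a prescribed weight \cite{LX,LOX}.

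We prove it in the following stronger form.

\begin{theo}\label{Main}
Let $M$ be a matroid weighted in an abelian group $G$, and let $H=\stab(\Sigma(M))$. For every subgroup $K\supset H$,
\[|\Sigma(M)/H|-|\Sigma(M)/K|\geq\sum_{Q\in G/H}r(E_Q)-\sum_{Q\in G/K}r(E_Q).\]
In particular, the Schrijver--Seymour conjecture is true.
\end{theo}

Some comments on this statement are in order:
\begin{itemize}
\item The conjecture is the case $K=G$. Kneser's theorem is its special case where $M$ is the direct sum of two matroids of rank one.
\item If $G$ is finite and $\sum_{Q\in G/K}r(E_Q)\geq r(M)+|G/K|-1$ for every subgroup $K$, then every element of $G$ is the weight of a base.
\item The bound is sharp, and not only for arithmetic progressions. In $G=\mathbb{F}_p^n$, take every non-zero vector, weighted by itself, together with $n-1$ further linearly independent vectors of weight $0$. The vector matroid obtained has $\Sigma(M)=G\setminus\{0\}$, and the bound is $|G|-1$.
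\end{itemize}

Section \ref{method} describes the method. We recall the proof of Theorem \ref{prime} by contraction, and we state three inequalities that make an induction possible in every finite group. Section \ref{proof} proves these inequalities and Theorem \ref{Main}. Section \ref{double} applies the theorem to subsums with a double bound on the number of terms. Two counting lemmas are proved in the annex.

\section{The contraction method}\label{method}

From now on, and until Subsection \ref{end}, the group $G$ is finite. We contract an element $x$ by turning it into a loop, so that the ground set does not change. Contracting a loop has no effect.

\subsection{Systems, defect and holes}

\begin{defi}
A \emph{system} $\M=(D_1,\dots,D_n;M)$ consists of $n\geq0$ non-empty subsets of $G$ and of a weighted matroid $M$. Its \emph{rank} is $r(M)$ and its \emph{elements} are those of $M$. For a subgroup $H$, we put
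\begin{align*}
\Sigma(\M)&=D_1+\dots+D_n+\Sigma(M),&
m_H(\M)&=\sum_{i=1}^n|D_i/H|+\sum_{Q\in G/H}r(E_Q),\\
d_H(\M)&=m_H(\M)-|\Sigma(\M)/H|,&
\rho_H(\M)&=|H|\,m_H(\M)-m_0(\M).
\end{align*}
We write $m=m_0$ for the \emph{mass} and $d=d_0$ for the \emph{defect}. We call $\rho_H$ the number of \emph{$H$-holes}.
\end{defi}

For subgroups $J\subset K$, let $\rho_{J,K}=\rho_K-\rho_J$. For a set $D$, let $\rho_{J,K}(D)=|D+K|-|D+J|$ and $\rho_K(D)=\rho_{0,K}(D)$. Then
\begin{gather}
\rho_{J,K}(\M)=\sum_{i=1}^n\rho_{J,K}(D_i)+\sum_{g\in G}\bigl(r(E_{g+K})-r(E_{g+J})\bigr),\label{holes}\\
|K|\,d_K(\M)=|J|\,d_J(\M)+\rho_{J,K}(\M)-\rho_{J,K}(\Sigma(\M)).\label{ident}
\end{gather}

We write $\M/x=(D_1,\dots,D_n;M/x)$. If $x$ is not a loop, we also define
\begin{gather*}
L_H(x)=\{g\in G\mid x\in\cl(E_{g+H})\},\qquad L(x)=L_0(x),\\
\M_x=(D_1,\dots,D_n,L(x);M/x).
\end{gather*}
To \emph{give the weight $g$ to $x$} means to add to $M$ a new element of weight $g$ parallel to $x$.

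\begin{lem}\label{basic}
Let $x$ be an element that is not a loop.
\begin{enumerate}
\item[(i)] $\Sigma(\M_x)=L(x)+\Sigma(\M/x)$ is contained in $\Sigma(\M)$, and these sets cover $\Sigma(\M)$ as $x$ varies.
\item[(ii)] $m_H(\M)=m_H(\M/x)+|L_H(x)/H|$. Hence $m(\M_x)=m(\M)$, $m_H(\M_x)\leq m_H(\M)$ and, for $J\subset K$,
\[\rho_{J,K}(\M)=\rho_{J,K}(\M/x)+|L_K(x)\setminus L_J(x)|\geq\rho_{J,K}(\M/x).\]
\item[(iii)] Giving the weight $g$ to $x$ replaces $L(x)$ by $L(x)\cup\{g\}$ and $\Sigma(\M)$ by $\Sigma(\M)\cup(g+\Sigma(\M/x))$. It increases $m_H(\M)$ by one if $g\notin L_H(x)$, and only adds a loop to $\M/x$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $I$ be a base of $M/x$ and let $g\in L(x)$. Since $x\notin\cl(I)$, some $y\in E_g$ lies outside $\cl(I)$, and $I\cup\{y\}$ is a base of $M$. Conversely, $w(x)\in L(x)$, and $B\setminus\{x\}$ is a base of $M/x$ whenever $B$ is a base containing $x$. This gives (i). Contracting $x$ lowers $r(E_Q)$ by one if $x\in\cl(E_Q)$, and leaves it unchanged otherwise. This gives (ii), and (iii) is immediate.
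\end{proof}

We will often use the exchange property in the following form:
\begin{equation}\label{exch}
\text{if } z\in\cl(E_g\cup\{e\})\setminus\cl(E_g),\text{ then } e\in\cl(E_g\cup\{z\})\setminus\cl(E_g).
\end{equation}

\subsection{A proof of the Schrijver--Seymour theorem}

The following argument is in substance that of \cite{SS}.

\begin{proof}
Contract the elements of a base one at a time. Lemma \ref{basic} provides $r=r(M)$ non-empty sets such that $L_1+\dots+L_r\subset\Sigma(M)$ and $\sum_i|L_i|=\sum_gr(E_g)$. The Cauchy--Davenport theorem concludes.
\end{proof}

In a general group, every sumset obtained in this way may be periodic while $\Sigma(M)$ is not, because different bases can produce different stabilizers. We therefore have to follow what happens to the defect when a contraction creates a period.

\subsection{Three inequalities}

For a set $W$, let $f_K(W)$ be the number of cosets of $K$ contained in $W$.

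\begin{theo}\label{three}
Let $\M$ be a system such that $W=\Sigma(\M)$ is aperiodic, let $d=d(\M)$ and let $K$ be a subgroup. Then
\begin{align}
m_K(\M_e)-f_K(W)&\geq d&&\text{for every non-loop }e,\tag{A}\label{A}\\
d_K(\M)&\geq d,\tag{B}\label{B}\\
\rho_K(\M/e)&\geq(d-1)(|K|-1)&&\text{for every element }e.\tag{C}\label{C}
\end{align}
\end{theo}

Inequality \eqref{B} is the one we want. By \eqref{ident}, it is equivalent to
\begin{equation}\label{Bholes}
\rho_K(\M)\geq d\,(|K|-1)+\rho_K(W),
\end{equation}
so it contains \eqref{C} when $e$ is a loop. Inequality \eqref{A} bounds the defect of $\M_e$ modulo its period. Inequality \eqref{C} says that a system with a large defect keeps many holes after a contraction. When we say that a system satisfies one of these inequalities, we mean for all $K$ and $e$.

The \emph{reduction} of $\M$ modulo a subgroup $S$ is the system over $G/S$ obtained by projecting the sets and the weights. It has the same rank, and the same numbers $m_H$ and $d_H$ for $H\supset S$. We say that $S$ is \emph{closed} for $\M$ if $\stab(\Sigma(\M)+S)=S$, that is, if the reduction has an aperiodic set of weights. For every non-empty set $X$, the subgroup $S=\stab(\Sigma(\M)+X)$ is closed, since any period of $\Sigma(\M)+S$ is a period of $\Sigma(\M)+S+X=\Sigma(\M)+X$. All the closed subgroups used below are of this form.

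The next lemma lifts \eqref{B} and \eqref{C} from a reduction.

\begin{lem}\label{lift}
Let $S$ be closed for $\M$, let $V=\Sigma(\M)+S$, let $K$ be a subgroup and let $J=K\cap S$. If the reduction of $\M$ modulo $S$ satisfies \eqref{B}, then
\begin{align}
m_J(\M)-m_K(\M)&\leq|V/J|-|V/K|,\tag{B1}\label{B1}\\
\rho_{J,K}(\M)&\geq d_S(\M)(|K|-|J|)+|Q\setminus V|,\tag{B2}\label{B2}
\end{align}
for every coset $Q$ of $K$ that meets $V$. If it satisfies \eqref{C}, then for every element $e$,
\begin{equation}
\rho_{J,K}(\M/e)\geq(d_S(\M)-1)(|K|-|J|).\tag{C1}\label{C1}
\end{equation}
\end{lem}

The last lemma of this section improves the factor $d_S(\M)$ in \eqref{B2} by one, in a situation produced by the contraction of two elements.

\begin{lem}\label{split}
Let $\N$ be a system whose reductions modulo closed subgroups all satisfy \eqref{B}. Let $Y=\Sigma(\N)$, let $T$ be closed for $\N$ and let $K$ be a subgroup. Let $A,B,Z$ be sets with $A\subset B\subset A\cup Z$. Suppose that for some $a\in A$, $c\in Z\cap B$ and $y\in Y$,
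\[a+c+y+K\not\subset A+Z+Y+T.\]
Then there is a proper subgroup $J$ of $K$ such that
\[\rho_{J,K}(\N)+\rho_{J,K}(B)\geq(d_T(\N)+1)(|K|-|J|).\]
\end{lem}

Lemmas \ref{lift} and \ref{split} are proved in the annex, independently of Section \ref{proof}.

Apart from Kneser's theorem, we borrow three classical tools: the Dyson transform (see \cite{Na}), the passage to the complement of a sumset, and the saturation of a summand, as in the isoperimetric proof of Kneser's theorem in \cite{Ba}. The counting of holes, and the simultaneous use of two sumsets in one coset in Lemma \ref{split}, are in the spirit of \cite{DGM,DV}.

\section{Sets of weights of bases}\label{proof}

We prove Theorem \ref{three} by induction on the rank, for all finite groups and all numbers $n$ of sets at once. In each positive rank, the inequalities are proved in the order \eqref{A}, \eqref{B}, \eqref{C}.

\subsection{Systems of rank zero}

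We begin with a reduction for \eqref{B} that will be used twice.

\begin{lem}\label{reduce}
Let $W=\Sigma(\M)$ be aperiodic, let $d=d(\M)$ and let $K$ be a subgroup. Suppose that $d_H(\M)\geq d$ for every proper subgroup $H$ of $K$, and that the reductions of $\M$ modulo non-zero closed subgroups satisfy \eqref{B}. If a non-zero proper subgroup $J$ of $K$ satisfies
\[\rho_{J,K}(\M)\geq(d-1)(|K|-|J|),\]
then $d_K(\M)\geq d$.
\end{lem}

\begin{proof}
If $W+J$ is $K$-periodic, then $\rho_{J,K}(W)=0$, and \eqref{ident} gives
\[|K|\,d_K(\M)\geq|J|\,d+(d-1)(|K|-|J|)>(d-1)|K|.\]
Otherwise, let $S=\stab(W+J)$ and $H=K\cap S$. Then $J\subset H\neq K$ and $W+S=W+H$, so \eqref{B1} gives $d_K(\M)\geq d_H(\M)\geq d$.
\end{proof}

\begin{prop}\label{rank0}
Theorem \ref{three} holds in rank zero.
\end{prop}

\begin{proof}
Only \eqref{B} needs a proof. Put $\psi(X)=|X|-|X/K|$. We must show that $\psi(D_1+\dots+D_n)\geq\sum_i\psi(D_i)$ when the sum is aperiodic. The partial sums are then aperiodic too, so it suffices to treat two sets $A$ and $B$. We use induction on $|G|$, then on $|K|$; the case $K=0$ is trivial. Kneser's theorem gives $d\leq1$. So if $K$ has a non-zero proper subgroup, Lemma \ref{reduce} applies.

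Let $K$ have prime order. We show by induction on $|B|$ that $\psi(A+B)\geq\psi(A)+\psi(B)$ whenever $A+B$ is not $K$-periodic. Choose $a\in A$ and $b\in B$ with $a+b+K\not\subset A+B$, and translate $B$ so that $b=0$. If $A+B=A$, then $B\subset\stab(A)$ and $K\cap\stab(A)=0$. Thus $\psi(B)=0$ and we are done.

Otherwise, take $a'\in A$ with $a'+B\not\subset A$, and let $A'=A\cup(B+a')$ and $B'=B\cap(A-a')$. Then $0\in B'\subsetneq B$ and $a\in A'+B'\subset A+B$, so $A'+B'$ is not $K$-periodic. The function $\psi$ is non-decreasing, supermodular and invariant under translation. Hence
\[\psi(A+B)\geq\psi(A'+B')\geq\psi(A')+\psi(B')\geq\psi(A)+\psi(B).\qedhere\]
\end{proof}

In the next three subsections, $r\geq1$ is fixed and Theorem \ref{three} is assumed in all ranks smaller than $r$. In particular, Lemmas \ref{lift} and \ref{split} apply to every system of rank smaller than $r$.

\subsection{The first inequality}

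\begin{prop}\label{propA}
Inequality \eqref{A} holds in rank $r$.
\end{prop}

\begin{proof}
Suppose that it fails for some system. Since \eqref{A} is an equality for $K=0$, the group is non-trivial and $W\neq G$. Append the set $G\setminus(-W)$ to the system. This adds $|G/H|-f_H(W)$ to each $m_H$. It also turns the set of weights into $G\setminus\{0\}$, because $g\notin W+(G\setminus(-W))$ is equivalent to $W-g\subset W$. We thus obtain a system $\M$ of rank $r$ with $\Sigma(\M)=G\setminus\{0\}$, for which one of the integers
\[\tau_H(x)=m_H(\M_x)-|G/H|\]
is smaller than $t=m(\M)-|G|$. Note that $\tau_0(x)=t$. We keep $G$ and the sets $D_i$ fixed, and choose such a system of rank $r$ with the largest possible mass.

\medskip\noindent\emph{Step 1. Generic elements and saturation.}
For each $a\in G$ with $r(E_a)>0$, we add an element $z_a$ of weight $a$ freely on the flat $\cl(E_a)$ (a principal extension, see \cite[Section 7.2]{Ox}). Since $z_a\in\cl(E_a)$, this changes neither the mass, nor $\Sigma(\M)$, nor the numbers $\tau_H(x)$ of the old elements. Writing $F_g=\cl(E_g)$ in the extended matroid, we have
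\begin{equation}\label{generic}
L(z_a)=\{g\in G\mid F_a\subset F_g\}.
\end{equation}

Giving a weight $g\notin L(x)$ to a non-loop $x$ increases $t$ by one. It increases $\tau_H(e)$ by at most one, for every $H$ and $e$. Indeed, if it enlarges $L(e)$, then $x\in\cl(E_g\cup\{e\})$ by \eqref{exch}, and the ranks of the sets $E_Q$ in $M/e$ do not change. By the maximality of the mass, this operation must therefore create the weight $0$. Hence
\[L(x)=G\setminus\bigl(-\Sigma(\M/x)\bigr).\]
Put $S_x=\stab(L(x))=\stab(\Sigma(\M/x))$. It follows that
\[\Sigma(\M_x)=G\setminus S_x\qquad\text{and}\qquad d_{S_x}(\M/x)=\tau_{S_x}(x).\]
By Lemma \ref{basic}(i), the intersection of all the subgroups $S_x$ is trivial.

\medskip\noindent\emph{Step 2. An extremal pair.}
Let $\tau<t$ be the minimum of $\tau_H(x)$ over all subgroups $H$ and all non-loops $x$. Choose a pair $(K,e)$ attaining it, with $|K|$ as small as possible. Then $K\neq0$.

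We have $K\subset S_e$. Otherwise $J=K\cap S_e$ is a proper subgroup of $K$ and every coset of $K$ meets $G\setminus S_e$. Then \eqref{B1}, applied to $\M_e$, gives $m_J(\M_e)-m_K(\M_e)<|G/J|-|G/K|$, that is $\tau_J(e)<\tau$, which is impossible.

So $L(e)$ is $K$-periodic, and $\rho_J(\M/e)=\rho_J(\M_e)=|J|\,\tau_J(e)-t$ for every subgroup $J$ of $K$. Since $\tau_J(e)>\tau$ for $J\neq K$, we get
\begin{equation}\label{few}
\rho_{J,K}(\M/e)<\tau\,(|K|-|J|)\qquad\text{for every proper subgroup $J$ of $K$.}
\end{equation}

Call a non-loop $z$ \emph{active} if $K\not\subset S_z$. An active element is not parallel to $e$. For such an element, \eqref{C1} applied to $\M/z$, together with \eqref{few} and Lemma \ref{basic}(ii), gives $\tau_{S_z}(z)\leq\tau$. By the choice of $\tau$ and $K$, we conclude that
\begin{equation}\label{large}
d_{S_z}(\M/z)=\tau\qquad\text{and}\qquad|S_z|\geq|K|\qquad\text{for every active $z$.}
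\end{equation}

\medskip\noindent\emph{Step 3. Contracting two elements.}
For an active $z$, put
\begin{gather*}
Y_z=\Sigma(\M/z/e),\qquad Z_z=\{g\mid e\in\cl(E_{g+S_z}\cup\{z\})\},\\
B_z=\{g\mid z\in\cl(E_g\cup\{e\})\}.
\end{gather*}
The set $Z_z$ is $S_z$-periodic, and $B_z\subset L(z)\cup Z_z$ by \eqref{exch}. By Lemma \ref{basic}(ii), applied to $\M/e$, every subgroup $J$ satisfies
\begin{equation}\label{own}
\rho_J(\M/e)\geq\rho_J(\M/z/e)+|(L(z)+J)\setminus B_z|.
\end{equation}

We claim that
\begin{equation}\label{Zsat}
Z_z=G\setminus\bigl(-(L(z)+Y_z)\bigr).
\end{equation}
The right-hand side is the set of those $g$ for which $g+Y_z\subset\Sigma(\M/z)$. It contains $Z_z$, by Lemma \ref{basic}(i) applied to $\M/z$ modulo $S_z$. Suppose that it contains some $g\notin Z_z$, and give the weight $g$ to $e$ in $\M/z$. The set of weights is unchanged, and $d_{S_z}$ becomes $\tau+1$. Then \eqref{C1} gives $\rho_{J,K}(\M/z/e)\geq\tau(|K|-|J|)$ for $J=K\cap S_z$, contrary to \eqref{few}. This proves \eqref{Zsat}.

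Let $T_z=\stab(Z_z)=\stab(L(z)+Y_z)$. This subgroup contains $S_z$ and is closed for $\M/z/e$. Write $T=T_z$. Inequality \eqref{A} for the reduction of $\M/z$ modulo $S_z$ gives
\[m_T(\M/z/e)+|Z_z/T|-\bigl(|G/T|-|L(z)/T|\bigr)\geq\tau.\]
By \eqref{Zsat} and Kneser's theorem, $|Z_z/T|\leq|G/T|-|L(z)/T|-|Y_z/T|+1$. Therefore
\begin{equation}\label{twodef}
d_{T_z}(\M/z/e)\geq\tau-1.
\end{equation}

\medskip\noindent\emph{Step 4. A family of subgroups.}
For a subgroup $J$ of $K$, put
\[\omega(J)=\rho_J(\M/e)-(\tau-1)(|J|-1),\]
and let $\mathcal{J}$ be the family of those $J$ for which $\omega(J)<|K|$. We have $\omega(K)=|K|-1+\tau-t$, so $K\in\mathcal{J}$.

Let $z$ be active. Then $\omega(J\cap S_z)\leq\omega(J)$, by \eqref{C1} for $\M/z$ and \eqref{large}. Also $\omega(J\cap T_z)\leq\omega(J)$, by \eqref{B2} for $\M/z/e$ and \eqref{twodef}. So $\mathcal{J}$ is stable under intersection with $S_z$ and with $T_z$.

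\smallskip\noindent\textbf{Claim.} \emph{For each non-zero $J\in\mathcal{J}$, there are an active $z$ and elements $a\in L(z)\setminus Z_z$ and $j\in J$ such that $a+j\in Z_z$. In particular, $J\not\subset T_z$.}
\smallskip

It suffices to prove this for a minimal non-zero member $J$ of $\mathcal{J}$. Some $S_x$ does not contain $J$, so there are $a\in G$ and $j\in J$ with $F_a\not\subset F_{a+j}$. Choose such a pair with $F_a$ maximal for inclusion, and let $z=z_a$. By \eqref{generic}, $a\in L(z)$ and $a+j\notin L(z)$. Hence $J\not\subset S_z$. So $z$ is active, and $J\cap S_z=0$ by the minimality of $J$.

For $s\in S_z$, we have $a+s\in L(z)$ and $a+s+j\notin L(z)$. Thus $F_a\subset F_{a+s}\not\subset F_{a+s+j}$, and the maximality of $F_a$ gives
\begin{equation}\label{const}
F_{a+s}=F_a\qquad\text{for all }s\in S_z.
\end{equation}

By \eqref{C1}, $\rho_J(\M/z/e)\geq(\tau-1)(|J|-1)$. If the coset $a+j+S_z$ were disjoint from $B_z$, then \eqref{own} and \eqref{large} would give $\omega(J)\geq|S_z|\geq|K|$, which is false. So some $g=a+j+s$, with $s\in S_z$, belongs to $B_z\setminus L(z)$. By \eqref{exch}, $g\in Z_z$ and $g\notin L(e)$. The first fact gives $a+j\in Z_z$. As $L(e)$ is $K$-periodic, the second gives $a+s\notin L(e)$, that is $e\notin F_a$. But $\cl(E_{a+S_z}\cup\{z\})=F_a$ by \eqref{const}, so $a\notin Z_z$. The claim is proved.

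\medskip\noindent\emph{Step 5. Conclusion.}
Apply the claim to $J=K$, and keep the resulting $z$, $a$ and $j$. Write $A=L(z)$.

Suppose first that $A+K\subset A\cup Z_z$. Since $a\notin Z_z$, \eqref{Zsat} provides $a'\in A$ and $y\in Y_z$ with $a+a'+y=0$. The coset $a'+(a+j)+y+K$ then contains $0$, whereas $A+Z_z+Y_z+T_z$ does not. We apply Lemma \ref{split} to $\N=\M/z/e$, with $B=A+K$ and $c=a+j$. By \eqref{twodef}, some proper subgroup $J$ of $K$ satisfies $\rho_{J,K}(\M/z/e)\geq\tau(|K|-|J|)$. This contradicts \eqref{few}.

Hence $(A+K)\setminus(A\cup Z_z)$ is non-empty. This set is $S_z$-periodic and disjoint from $B_z$, so \eqref{own} and \eqref{large} give
\begin{equation}\label{part1}
\rho_K(\M/e)\geq|K|+\rho_K(\M/z/e).
\end{equation}
Let $J_1=K\cap T_z$, which is a member of $\mathcal{J}$ different from $K$. The set $Y_z+T_z$ is $J_1$-periodic but not $K$-periodic, so it misses at least $|J_1|$ elements of some coset of $K$ that it meets. By \eqref{B2} and \eqref{twodef},
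\begin{equation}\label{part2}
\rho_{J_1,K}(\M/z/e)\geq(\tau-1)(|K|-|J_1|)+|J_1|.
\end{equation}

Now let $J$ be any non-zero member of $\mathcal{J}$. The claim provides an active $z'$ such that $J'=J\cap T_{z'}$ is a strictly smaller member of $\mathcal{J}$. We apply \eqref{C1} to the system $\M/z'/e$ and to the element $z$. With \eqref{twodef} for $z'$, this gives
\[\rho_{J',J}(\M/z/e)\geq\rho_{J',J}(\M/z'/e/z)\geq(\tau-2)(|J|-|J'|).\]
Descending in this way from $J_1$ to $0$, we obtain
\begin{equation}\label{part3}
\rho_{J_1}(\M/z/e)\geq(\tau-2)(|J_1|-1).
\end{equation}
The sum of \eqref{part1}, \eqref{part2} and \eqref{part3} is $\rho_K(\M/e)\geq|K|+1+(\tau-1)(|K|-1)$. This means that $\omega(K)>|K|$, which contradicts $K\in\mathcal{J}$.
\end{proof}

\subsection{The second inequality}

\begin{prop}\label{propB}
Inequality \eqref{B} holds in rank $r$.
\end{prop}

\begin{proof}
We use induction on $|G|$, then on $|K|$, and may assume that $K\neq0$. By Lemma \ref{basic}(i), there is a non-loop $b$ such that $V=\Sigma(\M_b)$ is not $K$-periodic. Let $S=\stab(V)$ and $J=K\cap S\neq K$.

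If $J=0$, then Lemma \ref{basic}(ii) and \eqref{B1} for $\M_b$ give
\[m(\M)-m_K(\M)\leq m(\M_b)-m_K(\M_b)\leq|V|-|V/K|\leq|W|-|W/K|,\]
which is \eqref{B}.

Suppose that $J\neq0$. The subgroup $S$ is closed for $\M/b$, and Kneser's theorem gives
\[f_S(W)\geq|V/S|\geq|L(b)/S|+|\Sigma(\M/b)/S|-1.\]
Proposition \ref{propA}, for the subgroup $S$ and the element $b$, then shows that $d_S(\M/b)\geq d-1$. By \eqref{B2},
\[\rho_{J,K}(\M)\geq\rho_{J,K}(\M/b)\geq(d-1)(|K|-|J|),\]
and Lemma \ref{reduce} applies.
\end{proof}

\subsection{The third inequality}

\begin{prop}\label{propC}
Inequality \eqref{C} holds in rank $r$.
\end{prop}

\begin{proof}
Consider a counterexample $(\M,e,K)$ with $|G|$ as small as possible. Keeping $G$ and the sets $D_i$ fixed, choose it with the largest mass, and then with $K$ minimal for inclusion. We have $K\neq0$, and $e$ is not a loop, by \eqref{Bholes}. The minimality of $K$ gives
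\begin{equation}\label{fewC}
\rho_{J,K}(\M/e)<(d-1)(|K|-|J|)\qquad\text{for every proper subgroup $J$ of $K$.}
\end{equation}

\medskip\noindent\emph{Step 1. Isolated missing weights.}
For every non-zero subgroup $H$, the set $W+H$ is $K$-periodic. Otherwise $S=\stab(W+H)$ is a non-zero closed subgroup that does not contain $K$. We have $d_S(\M)\geq d$ by Proposition \ref{propB}, and \eqref{C1}, which holds by the minimality of $|G|$, contradicts \eqref{fewC}.

Let $P=(W+K)\setminus W$, which is non-empty. We have just seen that $P\subset W+H$ for every non-zero subgroup $H$. Fix $p\in P$. Then every set that contains $W$ and avoids $p$ is aperiodic.

\medskip\noindent\emph{Step 2. Enlarging the system.}
Let $x$ be a non-loop, and write $U=\Sigma(\M/x)$. Suppose that some $g\notin L(x)$ satisfies $g+U\subset W$. Giving the weight $g$ to $x$ would increase $d$ by one and, by \eqref{holes}, $\rho_K(\M/e)$ by at most $|K|-1$. This contradicts the maximality of the mass. Hence
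\[G\setminus L(x)=(G\setminus W)-U.\]
It follows that $\stab(L(x))=\stab(\Sigma(\M_x))$. We denote this subgroup by $S_x$, or simply by $S$. It is closed for $\M/x$, and the intersection of all the $S_x$ is trivial by Lemma \ref{basic}(i).

Let $L'=G\setminus(p-U+S)$. This set contains $L(x)$, and Kneser's theorem for $(G\setminus W)-U$ gives
\[|L'\setminus L(x)|\geq|(G\setminus W)+S|-|S|.\]
Since $S$ is closed, $L'+U=G\setminus(p+S)$. Give to $x$ all the weights of $L'\setminus L(x)$. The resulting system $\M'$ has the set of weights $W'=W\cup(G\setminus(p+S))$, which is aperiodic by Step 1. Its defect $d'$ satisfies
\begin{equation}\label{dprime}
d'\geq d+\sum_R|R\cap W|\geq d,
\end{equation}
where $R$ runs over the cosets of $S$, other than $p+S$, that are not contained in $W$.

\emph{Suppose that $K\subset S$.} Then $L'\setminus L(x)$ is $K$-periodic, so $\rho_K(\M'/e)\leq\rho_K(\M/e)$ by \eqref{holes} and submodularity. Thus $\M'$ is again a counterexample, and $L'=L(x)$ by the maximality of the mass. Therefore $G\setminus W\subset p+S$.

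\emph{Suppose that $K\not\subset S$.} We apply Proposition \ref{propA} to $\M'$, with the subgroup $S$ and the element $x$. As $f_S(W')=|G/S|-1$ and $|L'/S|=|G/S|-|U/S|$, it gives $d_S(\M/x)\geq d'-1$. On the other hand, \eqref{C1} for $\M/x$ and \eqref{fewC} give $d_S(\M/x)\leq d-1$. So
\begin{equation}\label{tight}
d'=d\qquad\text{and}\qquad d_S(\M/x)=d-1.
\end{equation}
If $S\neq0$, every coset of $S$ that meets $P$ also meets $W$, by Step 1. Then \eqref{dprime} forces $P\subset p+S$. Moreover $x\neq e$, since otherwise \eqref{tight} and \eqref{B2} would contradict \eqref{fewC}.

We have shown that $L(e)$ is $K$-periodic, and that $P\subset p+S_x$ whenever $S_x\neq0$.

\medskip\noindent\emph{Step 3. The case where all the $S_x$ are non-zero.}
In this case $P=\{p\}$, so $|K|f_K(W)=|W|-(|K|-1)$. By Proposition \ref{propA},
\[\rho_K(\M/e)=\rho_K(\M_e)\geq|K|\bigl(d+f_K(W)\bigr)-m(\M)=(d-1)(|K|-1),\]
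a contradiction.

\medskip\noindent\emph{Step 4. The case where some $S_b$ is zero.}
The element $b$ is not parallel to $e$. Let $\N=\M/b/e$ and $Y=\Sigma(\N)$, and put
\[A=L(b),\qquad B=\{g\mid b\in\cl(E_g\cup\{e\})\},\qquad Z=\{g\mid e\in\cl(E_g\cup\{b\})\}.\]
We have $A\subset B\subset A\cup Z$ by \eqref{exch}. The set $\Sigma(\M_b)$ is aperiodic, so Kneser's theorem and \eqref{tight} give
\[|\Sigma(\M_b)|\geq|A|+|\Sigma(\M/b)|-1=m(\M)-d=|W|.\]
Thus $\Sigma(\M_b)=W$ and $d(\M_b)=d$.

By Lemma \ref{basic}(ii), $\rho_K(\N)+\rho_K(B)\leq\rho_K(\M/e)$. We may therefore choose a minimal subgroup $K_1$ of $K$ such that
\begin{equation}\label{Kone}
\rho_{K_1}(\N)+\rho_{K_1}(B)<(d-1)(|K_1|-1).
\end{equation}
Inequality \eqref{C} for $\M_b$ says that $\rho_{K_1}(\N)+\rho_{K_1}(A)\geq(d-1)(|K_1|-1)$. Hence $\rho_{K_1}(A)>\rho_{K_1}(B)$, and there are $a\in A$ and $j\in K_1$ such that $c=a+j\in B\setminus A$. By \eqref{exch}, $c\in Z\setminus L(e)$. Since $L(e)$ is $K$-periodic, $a\notin L(e)$. As $b\in\cl(E_a)$, it follows that $a\notin Z$.

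We have $a+A+Y\not\subset W$. Indeed, suppose the contrary and give the weight $a$ to $e$ in $\M/b$. The system $\M''$ obtained has mass $m(\M)-|A|+1$ and satisfies $A+\Sigma(\M'')=W$. So $\Sigma(\M'')$ is aperiodic, and $d(\M'')\geq d$ by Kneser's theorem. Inequality \eqref{C} for $\M''$ then contradicts \eqref{Kone}. We can thus choose $a'\in A$ and $y\in Y$ with $a+a'+y\notin W$.

Let $T=\stab(A+Z+Y)$, which is closed for $\N$. The set $A+Z+Y$ is contained in $W$, by Lemma \ref{basic}(i), so two applications of Kneser's theorem give
\[f_T(W)\geq|A/T|+|Z/T|+|Y/T|-2.\]
Inequality \eqref{A} for $\M_b$ reads $m_T(\N)+|A/T|+|Z/T|-f_T(W)\geq d$. Therefore $d_T(\N)\geq d-2$.

Finally, the coset $a'+c+y+K_1$ contains $a+a'+y$, so it is not contained in $A+Z+Y+T$. By Lemma \ref{split}, some proper subgroup $J$ of $K_1$ satisfies
\[\rho_{J,K_1}(\N)+\rho_{J,K_1}(B)\geq(d-1)(|K_1|-|J|).\]
Subtracting this from \eqref{Kone} shows that $J$ satisfies \eqref{Kone} as well, contrary to the minimality of $K_1$.
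\end{proof}

Propositions \ref{rank0} to \ref{propC} complete the proof of Theorem \ref{three}.

\subsection{Proof of Theorem \ref{Main}}\label{end}

\begin{proof}
After reduction modulo $H$, we may assume that $W=\Sigma(M)$ is aperiodic. If $G$ is finite, the statement is \eqref{B} for the system with no sets and with matroid $M$.

In general, we replace $G$ by the subgroup generated by the weights, and $K$ by its intersection with this subgroup. Consider the finite set $X=w(E)\cup(W+W-W)$. Since $G$ and $G/K$ are finitely generated, there is an integer $N\geq1$ such that the projections $\varphi:G\to G/NG$ and $G/K\to G/(K+NG)$ are injective on $X$ and on $X/K$ respectively. Applying $\varphi$ then changes none of the four terms of the inequality.

The set $\varphi(W)$ is aperiodic. Indeed, any of its periods has the form $\varphi(u-v)$ with $u,v\in W$. The injectivity gives $W+u-v=W$, so $u=v$. The result now follows from the finite case.
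\end{proof}

\section{Subsums with a double bound}\label{double}

We return to the subsums whose number of terms is bounded on both sides. The following definition agrees with that of \cite{EB} when $M$ is the free matroid on a subset of $\mathbb{F}_p$, each element being its own weight.

\begin{defi}
Let $M$ be a matroid weighted in an abelian group, and let $\alpha,\beta\geq0$ be integers with $\alpha+\beta\leq r(M)$. We denote by $\Sigma_\alpha^\beta(M)$ the set of the weights of the independent sets with at least $\alpha$ and at most $r(M)-\beta$ elements.
\end{defi}

\begin{coro}
Let $k=r(M)-\beta$ and $H=\stab(\Sigma_\alpha^\beta(M))$. Then
\[|\Sigma_\alpha^\beta(M)|\geq|H|\Bigl(\sum_{\substack{Q\in G/H\\ Q\neq H}}\min\{k,r(E_Q)\}-\max\{0,\alpha-r(E_H)\}+1\Bigr).\]
\end{coro}

\begin{proof}
Add to $M$ a set of $k-\alpha$ coloops of weight $0$, and truncate to rank $k$. The weights of the bases of this matroid form the set $\Sigma_\alpha^\beta(M)$. The class of a coset $Q\neq H$ has rank $\min\{k,r(E_Q)\}$, and the class of $H$ has rank $\min\{k,r(E_H)+k-\alpha\}$. It remains to apply Theorem \ref{Main}.
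\end{proof}

The bound is reached when all the elements have weight $1$ in $\mathbb{Z}$. For a free matroid, it follows from \cite{DGM}. For a graphic matroid, it counts the weights of the forests whose number of edges lies in a given interval.

\begin{rem}
The corollary allows repeated weights, and its bound is linear in the number of elements. It therefore does not contain the quadratic bounds of \cite{DH,EB} for distinct elements of $\mathbb{F}_p$, nor the quadratic bound conjectured in \cite{EB}.
\end{rem}

\section*{Annex: Proofs of the counting lemmas}

\subsection*{Lifting from a reduction}

\begin{proof}[Proof of Lemma \ref{lift}]
A set $D_i$ can be seen as a matroid of rank one whose elements are their own weights. In the computation of $m_H$ and $\rho_H$, we may thus replace the system by a direct sum of matroids. We use the following consequence of submodularity: if $X_i\subset X_i'$ for all $i$, then
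\begin{equation}\label{subm}
r\Bigl(\bigcup_iX_i'\Bigr)-r\Bigl(\bigcup_iX_i\Bigr)\leq\sum_i\bigl(r(X_i')-r(X_i)\bigr).
\end{equation}

Let $Q$ be a coset of $K$, and let the $Q_i$ be the cosets of $J$ contained in $Q$. The sets $Q_i+S$ are the distinct cosets of $S$ contained in $Q+S$. By \eqref{subm},
\[\sum_ir(E_{Q_i})-r(E_Q)\leq\sum_ir(E_{Q_i+S})-r(E_{Q+S}).\]
When we sum over $Q$, each coset of $K+S$ occurs $|S|/|J|$ times. With \eqref{B} for the reduction, this gives
\[m_J-m_K\leq\frac{|S|}{|J|}(m_S-m_{K+S})\leq\frac{|S|}{|J|}\bigl(|V/S|-|V/(K+S)|\bigr)=|V/J|-|V/K|,\]
which is \eqref{B1}.

Now let $R$ be a coset of $S$, and let the $R_i$ be the cosets of $J$ contained in $R$. By \eqref{subm},
\[r(E_{R+K})-r(E_R)\leq\sum_i\bigl(r(E_{R_i+K})-r(E_{R_i})\bigr).\]
Let $\overline{\M}$ be the reduction modulo $S$, and let $\overline{K}=(K+S)/S$, a group of order $|K|/|J|$. Summing over $R$ and using \eqref{holes}, we get
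\[\rho_{J,K}(\M)\geq|J|\,\rho_{\overline{K}}(\overline{\M}).\]
The same inequality holds for $\M/e$, so \eqref{C1} follows from \eqref{C} for $\overline{\M}$. Finally, \eqref{B2} follows from \eqref{Bholes} for $\overline{\M}$, because $|J|\,\rho_{\overline{K}}(V/S)\geq|Q\setminus V|$.
\end{proof}

\subsection*{Two sumsets in one coset}

\begin{proof}[Proof of Lemma \ref{split}]
Let $Q_1=a+K$ and $Q_2=c+K$, both of which meet $B$. Put
\begin{gather*}
X_0=\bigl((A\cap Q_1)+(Z\cap Q_2)\bigr)\cup\bigl((Z\cap Q_1)+(A\cap Q_2)\bigr),\\
Y_0=(Y+T)\cap(y+K).
\end{gather*}
By hypothesis, $X_0+Y_0$ is a non-empty proper subset of a coset of $K$. Its stabilizer $J$ is thus a proper subgroup of $K$. The sets $X_0+J$ and $Y_0+J$ both have stabilizer $J$, and the pigeonhole principle gives
\begin{equation}\label{pigeon}
|X_0+J|+|Y_0+J|\leq|K|.
\end{equation}

Let $\eta=\rho_{J,K}(B)$. We claim that
\begin{equation}\label{Xlarge}
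|X_0+J|\geq|K|-|J|-\eta.
\end{equation}
Put $A_i=(A+J)\cap Q_i$ and $Z_i=(Z+J)\cap Q_i$, so that $A_i\cup Z_i$ contains $(B+J)\cap Q_i$. If $Q_1=Q_2$, then $|A_1|+|Z_1|\geq|K|-\eta$, and \eqref{Xlarge} is Kneser's theorem for $A_1+Z_1$.

If $Q_1\neq Q_2$, consider the following non-empty subsets of $K\times\mathbb{Z}/2\mathbb{Z}$:
\begin{align*}
A'&=\bigl((A_1-a)\times\{0\}\bigr)\cup\bigl((A_2-c)\times\{1\}\bigr),\\
Z'&=\bigl((Z_1-a)\times\{0\}\bigr)\cup\bigl((Z_2-c)\times\{1\}\bigr).
\end{align*}
They satisfy $|A'|+|Z'|\geq2|K|-\eta$. The part of $A'+Z'$ above $1$ is a translate of $X_0+J$. Hence the stabilizer $H$ of $A'+Z'$ meets $K\times\{0\}$ exactly in $J\times\{0\}$. If $H=J\times\{0\}$, Kneser's theorem gives
\[|X_0+J|+|K|\geq|A'+Z'|\geq2|K|-\eta-|J|.\]
Otherwise $|H|=2|J|$ and the two parts of $A'+Z'$ have the same size, so $2|X_0+J|\geq2|K|-\eta-2|J|$. In both cases \eqref{Xlarge} follows.

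Let $V=Y+T+J$ and $S=\stab(V)$, which is closed for $\N$. The subgroup $K\cap S$ stabilizes $V\cap(y+K)=Y_0+J$, so $K\cap S=J$. Inequality \eqref{B} for the reduction modulo $T$ gives $d_S(\N)\geq d_T(\N)$. We now apply \eqref{B2} with $Q=y+K$, and then \eqref{pigeon} and \eqref{Xlarge}:
\[\rho_{J,K}(\N)\geq d_T(\N)(|K|-|J|)+|K|-|Y_0+J|\geq(d_T(\N)+1)(|K|-|J|)-\eta.\qedhere\]
\end{proof}

\end{document}
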